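# A period–index inequality for Brauer classes split by Calabi–Yau varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ho and Lieblich asked whether Calabi–Yau varieties of some fixed dimension split all Brauer classes. We show that they do not. Over an iterated Laurent series field with algebraically closed residue field of characteristic zero, a class split by a Calabi–Yau $n$-fold satisfies $\operatorname{ind}\le C_n\operatorname{per}^n$, and the exponent is optimal. We also determine which classes over these fields are split by a genus one curve. This gives counterexamples of index 8 and 9 to the Clark–Saltman question. The proofs make the Galois group act on limits of Ricci-flat metrics.

## 1. Introduction

A variety $X$ over a field $K$ *splits* $\alpha\in\operatorname{Br}(K)$ if $\alpha_X=0$. We call $X$ *Calabi–Yau* if it is smooth, projective and geometrically connected, with torsion canonical bundle. This includes torsors under abelian varieties, hyperkähler varieties and strict Calabi–Yau varieties.

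Throughout, $k$ is algebraically closed of characteristic zero and
$$F=k(\!(t_1)\!)\cdots(\!(t_m)\!).$$
For $m\ge 2r$, the class $\alpha_{r,e}=(t_1,t_2)_e+\dots+(t_{2r-1},t_{2r})_e$ has period $e$ and index $e^r$.

### Previous results

Clark and Saltman asked whether every Brauer class is split by a genus one curve. This holds in index at most 5 [dJH], for cyclic classes over fields containing $\overline{\mathbb Q}$ [AA, Theorem C], and over number fields [AAS].

Ho and Lieblich [HL] proved that every class is split by a torsor under an abelian variety. They asked whether its dimension can be bounded, and whether Calabi–Yau varieties of a fixed dimension suffice.

Reichstein and Scavia [RS] answered the questions about genus one curves and abelian torsors negatively. For a prime $p$, they showed that no torsor under a $g$-dimensional abelian variety splits $\alpha_{r,p}$ if $r\ge 5g^2+2g$ ($p$ odd) or $r\ge 9g^2+2g-1$ ($p=2$). For $g=1$ they need $r\ge6$ and $r\ge7$ respectively, so their smallest counterexample has index 128. Ofek, Reichstein and Scavia [ORS] extended this to torsors under other groups, with the same bounds.

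These proofs use the torsion points of an abelian variety. They do not apply to general Calabi–Yau varieties, for which no boundedness theorem is available either.

### New results

**Theorem A.** *For each $n\ge1$ there is a constant $C_n$, depending only on $n$, with the following property. If a Calabi–Yau $n$-fold over $F$ splits $\alpha\in\operatorname{Br}(F)$, then*
$$\operatorname{ind}(\alpha)\le C_n\operatorname{per}(\alpha)^n .$$

**Corollary.**

1. *If $r>n+\log_2C_n$, no Calabi–Yau variety of dimension at most $n$ splits $\alpha_{r,2}\in\operatorname{Br}\mathbb Q(t_1,\dots,t_{2r})$. So the Calabi–Yau question of Ho and Lieblich has a negative answer.*
2. *If $r\ge2$ and $e>C_{r-1}$, the least dimension of a Calabi–Yau variety over $F$ splitting $\alpha_{r,e}$ is exactly $r$. The same holds for abelian torsors.*

The lower bounds follow from Theorem A, after multiplying by elliptic curves to adjust the dimension. For the upper bound in (2), each symbol is split by a genus one curve [AA], so a product of $r$ such curves splits $\alpha_{r,e}$. In particular the exponent $n$ in Theorem A is optimal.

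The method also controls rational points.

**Theorem B.** *Every Calabi–Yau $n$-fold over $F$ has a point over a finite Galois extension whose group contains a subgroup of index at most $C_n$ generated by $2n$ elements.*

In dimension one we obtain a complete answer.

**Theorem C.** *A class $\alpha\in\operatorname{Br}(F)$ is split by a genus one curve if and only if $\operatorname{ind}(\alpha)=\operatorname{per}(\alpha)$ or $\operatorname{ind}(\alpha)=4$.*

If $p^2\mid N$ and $N\ne4$, then $(t_1,t_2)_{N/p}+(t_3,t_4)_p$ is therefore a counterexample of index $N$ to the Clark–Saltman question. Index 4 has no counterexample. Over a field containing $\overline{\mathbb Q}$, a counterexample of squarefree index would give, by [AA], a noncyclic division algebra of prime degree.

Our constants $C_n$ are ineffective. Unlike [RS], we need characteristic zero.

### Method

We spread $X$ out over a punctured polydisc and give the fibres their Ricci-flat metrics. Near the origin the monodromy is almost isometric in an averaged sense. It therefore acts isometrically on two limit spaces, taken at different scales. Nonnegative Ricci curvature bounds the ranks of the finite groups that act.

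The choice of $F$ and $\alpha_{r,e}$ follows [RS]. The blow-up induction and the use of almost isometric flows come from Kapovitch–Wilking [KW]. Section 4 adapts estimates of Boucksom–Jonsson [BJ] and Li–Tosatti [LT] to several parameters.

## 2. Nonnegative Ricci curvature

### 2.1. Background

Fix $N$. A *space* means an $\mathrm{RCD}(0,N)$ metric measure space $(Z,\mathfrak m)$, possibly a point. Convergence is pointed measured Gromov–Hausdorff convergence with normalized measures. We pass to subsequences freely and write $|xy|$ for distance.

We use the following facts, collected with references in [SZ, §2].

**(R1)** Closed $N$-manifolds with $\operatorname{Ric}\ge0$ are spaces. Spaces satisfy the Bishop–Gromov inequality. Any sequence of pointed spaces with closed isometry groups subconverges equivariantly, and the quotients converge to the quotient of the limit. The quotient of a space by a finite group of measure-preserving isometries is a space (Galaz-García–Kell–Mondino–Sosa).

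**(R2)** There is an integer $\dim Z\le N$ such that almost every point is *regular*, meaning that its unique tangent cone is $\mathbb R^{\dim Z}$ (Bruè–Semola). Dimension is lower semicontinuous under convergence (Kitabeppu). The measure $\mathfrak m$ is absolutely continuous with respect to Hausdorff measure of dimension $\dim Z$; for this see [KM].

**(R3)** A line in a space splits off a factor $\mathbb R$ (Gigli). Hence $Z=\mathbb R^l\times Z'$, with product measure, where $Z'$ is a space without lines.

**(R4)** The isometry group of a space is a Lie group. The fixed set of a nontrivial isometry has measure zero (Sosa; Guijarro–Santos-Rodríguez).

**(R5)** If $(Z_i,z_i)\to\mathbb R^l$, there are sets $U_i\subset B(z_i,1)$ of relative measure tending to 1 with the following property. For any $x_i\in U_i$ and $\lambda_i\to\infty$, every limit of $(\lambda_iZ_i,x_i)$ splits off $\mathbb R^l$ (Mondino–Naber).

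**Lemma 2.1.** *Let $(Z_i,z_i)\to(Z,z)$. Let $E_i\subset B(z_i,L)$ have measure bounded below, and let $\lambda_i^0\to\infty$. Along a subsequence there are $x_i\in E_i$ such that, for any $\lambda_i\ge\lambda_i^0$, every limit of $(\lambda_iZ_i,x_i)$ splits off $\mathbb R^{\dim Z}$.*

*Proof.* The measures $\mathfrak m_i|_{E_i}$ subconverge to a nonzero measure $\nu\le\mathfrak m$. Take a regular point where $\nu$ has positive density, and points $q_i$ converging to it.

Choose $r_i\to0$ slowly enough that $r_i\lambda_i^0\to\infty$, that $(r_i^{-1}Z_i,q_i)\to\mathbb R^{\dim Z}$, and that $E_i$ has density bounded below in $B(q_i,r_i)$. For large $i$, the set $E_i$ then meets the set $U_i$ given by (R5). ∎

### 2.2. Finite abelian groups of isometries

For a finite abelian group $G$ and an integer $h\ge0$, put
$$\delta_h(G)=\max_{e\ge1}\ |G/eG|\,/\,e^h .$$
This is nonincreasing in $h$. For a subgroup $H$ we have
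$$\delta_{h+l}(G)\le\delta_h(H)\,\delta_l(G/H).\tag{2.1}$$
Taking $e$ to be the $(h+1)$st largest invariant factor shows that $G$ has an $h$-generated subgroup of index at most $\delta_h(G)$.

**Proposition 2.2.** *There is a constant $K_N$ such that $\delta_{\dim Z}(G)\le K_N$ whenever a finite abelian group $G$ acts faithfully on a space $Z$ by measure-preserving isometries.*

*Proof.* All finite groups below act in this way. A sequence of groups is *small* if their elements tend to the identity uniformly on balls of fixed radius about the base points.

*Step 1: a torus $T$ acting faithfully and isometrically on $Z$ has $\dim T\le h:=\dim Z$.*

By (R4), some regular point $z$ is fixed by no nontrivial torsion element. Its orbit is then homeomorphic to $T$.

Fix $\epsilon>0$. For all small $r$, the ball of radius $r$ about $z$ in the orbit is covered by $C_h\epsilon^{-h}$ balls of radius $\epsilon r$ centred on the orbit. By homogeneity the same holds at every point of the orbit. Iterating, and letting $\epsilon\to0$, shows that the orbit has Hausdorff dimension at most $h$. Hence $\dim T\le h$.

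*Step 2: if $(Z_i,z_i,G_i)\to(Z,z,G)$ and the orbits $G_iz_i$ have bounded diameter, there are small subgroups $G_i'\subset G_i$ with $\delta_{\dim G}(G_i/G_i')$ bounded.*

The group $G$ is a compact abelian Lie group. Convergence gives maps $f_i:G_i\to G$ whose defect $f_i(gg')-f_i(g)-f_i(g')$ tends uniformly to zero. The defect is a 2-cocycle with values in $\operatorname{Lie}G$. By averaging, it is the coboundary of a cochain tending uniformly to zero. So we may take the $f_i$ to be homomorphisms. Their kernels are small, and their images have $\delta_{\dim G}\le|\pi_0G|$.

*Step 3: if $Z_i\to Z$, $\dim Z_i\le h$, and $H_i$ is small, then $\delta_{h-\dim Z}(H_i)$ is bounded along a subsequence.*

We use descending induction on $l=\dim Z\le h$. We may assume that every $H_i$ is nontrivial.

The quotients $Z_i/H_i$ also converge to $Z$. Apply Lemma 2.1 to them, taking $E_i$ to be the image of the non-fixed points of $B(z_i,1)$ and
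$$1/\lambda_i^0=\sup_{x\in B(z_i,1)}\operatorname{diam}(H_ix).$$
Lift the resulting points to $x_i\in B(z_i,1)$ and set $1/\lambda_i=\operatorname{diam}(H_ix_i)$. Then $(\lambda_iZ_i,x_i,H_i)\to(Y,y,H)$, where $Hy$ has diameter 1 and $Y/H$ splits off $\mathbb R^l$.

Lines lift along the submetry $Y\to Y/H\to\mathbb R^l$. By (R3), this map is the projection of a splitting $Y=\mathbb R^l\times Y'$. The group $H$ preserves the projection, so it acts faithfully on $Y'$. Thus $Y'$ is not a point, and $l<\dim Y\le h$. For $l=h$ this is a contradiction, which starts the induction.

In general, Steps 1 and 2 give subgroups $H_i'$, small in $\lambda_iZ_i$, with $\delta_{\dim Y-l}(H_i/H_i')$ bounded. By induction $\delta_{h-\dim Y}(H_i')$ is bounded along a subsequence. Now apply (2.1).

*Step 4.* Suppose that $\dim Z_i=h$ and $\delta_h(G_i)\to\infty$. Rescale so that one orbit has diameter at most 1, and pass to a limit $Z$. Steps 1 and 2 bound $\delta_{\dim Z}(G_i/G_i')$, and Step 3 bounds $\delta_{h-\dim Z}(G_i')$ along a subsequence. This contradicts (2.1). ∎

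### 2.3. Two estimates on manifolds

**Lemma 2.3.** *Let $M$ be a compact connected Riemannian manifold, possibly with corners. Suppose its normalized volume $\mu$ is doubling and satisfies the $L^1$ Poincaré inequality on balls. Let $\psi$ be a smooth map to a connected Riemannian manifold, with $\int|d\psi|^2d\mu\le E^2$. Then $\psi$ is $C_\epsilon E$-Lipschitz outside a set of measure at most $\epsilon$. Here $C_\epsilon$ depends only on $\epsilon$ and on the doubling and Poincaré constants.*

*Proof.* Apply [HK, Theorem 3.2] to the compositions of $\psi$ with distance functions. This gives
$$|\psi(x)\psi(y)|\le C\,|xy|\,\big(\mathcal M|d\psi|(x)+\mathcal M|d\psi|(y)\big),$$
where $\mathcal M$ is the maximal operator. Now use the maximal inequality. ∎

The constants are uniform for closed $N$-manifolds with $\operatorname{Ric}\ge0$. They are also uniform for products of a fixed compact connected manifold with cubes and flat tori of arbitrary sizes.

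**Lemma 2.4.** *Let $g_s$, $0\le s\le1$, be a piecewise smooth path of metrics with $\operatorname{Ric}\ge0$ on a closed connected $N$-manifold. Suppose they all have the same normalized volume $\mu$. Then for every $r>0$,*
$$\int\frac1{\mu(B_0(x,r))}\int_{B_0(x,r)}\min\Big(1,\frac{\big||xy|_1-|xy|_0\big|}{r}\Big)\,d\mu(y)\,d\mu(x)\le C(N)\int_0^1\!\!\int|\dot g_s|_{g_s}\,d\mu\,ds .$$

*Proof.* Rescale so that $r=1$. Almost everywhere, $\big|\partial_s|xy|_s\big|$ is at most the integral of $|\dot g_s|$ along a minimizing geodesic from $x$ to $y$. For a $g_s$-ball $B$ of radius $L$, the segment inequality [CC, Theorem 2.11] therefore gives
$$\iint_{B\times B}\big|\partial_s|xy|_s\big|\le CL\,\mu(B)\int_{2B}|\dot g_s| .$$
Summing over a cover of bounded overlap gives
$$\int\frac1{\mu(B_s(x,L))}\int_{B_s(x,L)}\big|\partial_s|xy|_s\big|\le CL\int|\dot g_s|.\tag{2.2}$$

Put $k_s(x,y)=e^{-|xy|_s}\big/\int e^{-|xz|_s}d\mu(z)$. By Bishop–Gromov, the denominator is comparable to $\mu(B_s(x,1))$. Summing (2.2) over integers $L\ge1$ with weights $L^Ne^{-L}$ gives
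$$I_s:=\iint k_s\,\big|\partial_s|xy|_s\big|\le C\int|\dot g_s| .$$
Differentiating the definition of $k_s$ gives $\iint|\partial_sk_s|\le2I_s$.

Hence the function
$$s\mapsto\iint k_s\min\big(1,\big||xy|_s-|xy|_1\big|\big)$$
has derivative at most $3I_s$ in absolute value. It vanishes at $s=1$. Its value at $s=0$ dominates a constant multiple of the left side of the lemma. ∎

## 3. Reduction to a theorem on degenerations

### 3.1. The field $F$

Let $\Gamma=\mathbb Z^m$ be the dual of the lattice of monomials in the $t_i$, and fix compatible roots of unity. The finite extensions of $F$ are the fields $F_\Lambda=F(t^\chi:\chi\in\Lambda^\vee)$, where $\Lambda\subset\Gamma$ has finite index. Their Galois groups are $\Gamma/\Lambda$.

Brauer classes correspond to alternating forms $\beta:\Gamma\times\Gamma\to\mathbb Q/\mathbb Z$. The symbol $(t_i,t_j)_e$ corresponds to $(x,y)\mapsto(x_iy_j-x_jy_i)/e$. The group $A=\Gamma/\operatorname{rad}\beta$ has exponent $\operatorname{per}(\alpha)$ and order $\operatorname{ind}(\alpha)^2$; see [Br].

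### 3.2. Spreading out

Let $X$ be a Calabi–Yau $n$-fold over $F$. For Theorems A and C, suppose it splits $\alpha$. Replacing $X$ by its canonical cover, we may assume that its canonical bundle is trivial.

All the data involve only countably many elements of $k$. By the Ax–Kochen–Ershov theorem we may therefore take $k=\mathbb C$. By the same theorem, the henselization $F^h$ of $\mathbb C(t_1,\dots,t_m)$ in $F$ is an elementary valued subfield.

Write $X$ as a member $\mathfrak X_u$ of an algebraic family over $\mathbb Q$ of Calabi–Yau $n$-folds with trivial canonical bundle. Having a rational map of given degree to a Severi–Brauer variety of $\alpha$ is a first-order condition on $u$. So for Theorems A and C we may take $u$ to be defined over $F^h$.

For Theorem B we use relative quantifier elimination [Ba]. It gives finitely many polynomials $f_\nu$ with the following property. In any henselian field $L$ of residue characteristic zero, whether $\mathfrak X_u(L)$ is empty depends only on the classes of the $f_\nu(u)$ in $\{0\}\cup L^\times/(1+\mathfrak m_L)$. The fields $F^h$ and $F$ have the same set of such classes. So we can move $u$ into $F^h$ without changing, for any $\Lambda$, whether there is an $F_\Lambda$-point.

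The field $F^h$ is the filtered union of the rings $\mathbb C[t']_{(t')}^h[1/t'_1\cdots t'_m]$, where $t'$ runs over bases of monomials of positive valuation. After a monomial change of variables and resolution of singularities, we obtain:

- a smooth connected affine variety $\mathcal B$, étale over $\mathbb A^m$ via $t$, with a single point $0$ over the origin;
- a projective morphism $f:\overline{\mathcal X}\to\mathcal B$ with $\overline{\mathcal X}$ smooth and connected, such that $D=\{t_1\cdots t_m=0\}_{\rm red}=\sum D_j$ has simple normal crossings;
- a smooth family $\mathcal X=\overline{\mathcal X}\setminus D$ with connected fibres and a nowhere vanishing relative $n$-form $\eta$, whose base change to $F$ is $X$.

For Theorems A and C we also arrange that $\alpha$ vanishes in $\operatorname{Br}\mathbb C(\mathcal X)$.

### 3.3. An essential stratum

Put
$$\tilde\eta=\eta\wedge d\log t_1\wedge\dots\wedge d\log t_m,\qquad a_j=(\operatorname{ord}_{D_j}t_i)_i\in\Gamma,\qquad\lambda_j=1+\operatorname{ord}_{D_j}\tilde\eta .$$
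Each $a_j$ is nonzero with nonnegative entries. We only consider index sets $J$ for which $D_J=\bigcap_{j\in J}D_j$ is nonempty. Write $D_J^\circ$ for the complement in $D_J$ of the other divisors. On $\mathbb R^J$ put $a_J(u)=\sum u_ja_j$ and $\lambda(u)=\sum\lambda_ju_j$.

Choose $w\in\mathbb R^m_{>0}$ with $\mathbb Q$-linearly independent coordinates. We impose one more open condition. Whenever $a_J$ is invertible and $\chi$ is a coordinate of $a_J^{-1}$, the number $\chi(w)$ must have the same sign as the valuation of $t^\chi$. This is possible because there are only finitely many such $\chi$.

Consider the compact polytopes
$$P_J(w)=\{u\in\mathbb R^J_{\ge0}:a_J(u)=w\}.$$
Since $f$ is proper and surjective, some $P_J(w)$ is nonempty. By the choice of $w$, every nonempty one has dimension $|J|-m$ and meets $\mathbb R^J_{>0}$. Each of its vertices has exactly $m$ nonzero coordinates.

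The value of $\lambda$ at a vertex is a rational linear form evaluated at $w$. Let $\kappa$ be the form giving the least value among all vertices of all the polytopes. Call $J$ *essential* if $P_J(w)\ne\emptyset$ and $\lambda=\kappa\circ a_J$ on $\mathbb R^J$.

Fix an essential set $I$ of maximal size $m+d$, and a connected component $Y$ of $D_I^\circ$. Then $\dim Y=n-d$. The closure $\overline Y$ lies over $0$, so it is compact.

Let $\widehat{\mathcal X}$ be the real oriented blow-up of $\overline{\mathcal X}$ along $D$. It is a manifold with corners, and $\frac1{2\pi}\arg t$ extends to a smooth map
$$\theta:\widehat{\mathcal X}\to\mathbb R^m/\Gamma .$$
The preimage $\widehat Y$ of $Y$ is a principal bundle under $T^I=\mathbb R^I/\mathbb Z^I$, and $\theta|_{\widehat Y}$ is equivariant via $a_I$. Define finite-index subgroups
$$\Gamma_0=a_I(\mathbb Z^I)\ \subset\ \Gamma_1=\theta_*\pi_1(\widehat Y)\ \subset\ \Gamma .$$

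From now on $N=2n$. The following is the main technical result.

**Theorem 3.1.** *There are spaces $Z_1$ and $Z_0=\mathbb R^l\times Z'$ with*
$$\dim Z_1\le\min(d,l),\qquad\dim Z_0\le2n-d,$$
*and faithful actions by measure-preserving isometries of $\Gamma/\Gamma_1$ on $Z_1$ and of $\Gamma_1/\Gamma_0$ on $Z'$.*

*The space $Z_0$ is a pointed limit of Ricci-flat fibres of fixed volume. The space $Z_1$ is a compact limit of the same fibres, rescaled by factors tending to zero.*

We prove this in Sections 4–6. Put $K=K_{2n}\ge1$ and $C_n=K^2$. Since $\dim Z_1+\dim Z'\le2n-d$, Proposition 2.2 and (2.1) give
$$\delta_d(\Gamma/\Gamma_1)\le K,\qquad\delta_{2n-d}(\Gamma/\Gamma_0)\le K^2.\tag{3.1}$$

### 3.4. Proof of Theorem A

Let $e=\operatorname{per}(\alpha)$. We first show that
$$\beta(\Gamma_0,\Gamma_1)=0 .$$
Lift $e\beta$ to an integral alternating form $\tilde\beta$. For $j\in I$, put $\chi=\tilde\beta(a_j,\cdot)$. Since $\chi(a_j)=0$, the monomial $t^\chi$ restricts to a unit on $D_j^\circ$.

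By the tame symbol formula, this unit or its inverse is the residue of $\alpha$ along $D_j$. The residue vanishes, so the unit is an $e$th power. Its winding numbers are therefore divisible by $e$. Any loop in $\widehat Y$ can be pushed into the preimage of $D_j^\circ$. Hence $\chi(\Gamma_1)\subset e\mathbb Z$, as required.

The images $A_0,A_1$ of $\Gamma_0,\Gamma_1$ in $A$ are thus orthogonal under a perfect pairing. So $|A_0||A_1|\le|A|$. Since $e$ kills $A$, (3.1) gives
$$\operatorname{ind}(\alpha)^2=|A|\le|A/A_0|\,|A/A_1|\le K^2e^{2n-d}\cdot Ke^d\le C_n^2e^{2n}.\tag{3.2}$$
∎

### 3.5. Proof of Theorem B

Let $J\subset I$ be the support of a vertex of $P_I(w)$, and put $\Lambda=a_J(\mathbb Z^J)$. The group $\Gamma_0/\Lambda$ is generated by $d$ elements. By (3.1), $\delta_{2n}(\Gamma/\Lambda)\le C_n$.

At a point of $D_J^\circ$, choose local equations $z_j$ of the $D_j$, for $j\in J$. Since $a_J$ is invertible, we can absorb units and assume $t=\prod z_j^{a_j}$. A transverse slice gives a map $\operatorname{Spec}\mathbb C[\![z]\!]\to\overline{\mathcal X}$.

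Send $z_j$ to $t^{\chi_j}\in F_\Lambda$, where the $\chi_j$ are the coordinates of $a_J^{-1}$. Since $\chi_j(w)>0$, these monomials have positive valuation. So we get an embedding $\mathbb C[\![z]\!]\to F_\Lambda$ over $\mathbb C[\![t]\!]$, and hence a point of $X(F_\Lambda)$. ∎

## 4. The metrics on the fibres

Write $t_i=e^{2\pi\mathrm i\tau_i}$, and let $X_\tau$ be the corresponding fibre near $0\in\mathcal B$. Fix a small $\varepsilon>0$. We let $R\to\infty$ and let $\tau$ range over
$$\mathbb B_R=\{\tau\in\mathbb C^m:|\tau-\mathrm iRw|<\varepsilon R\}.$$
In Sections 4–6, constants $C$ and those implicit in $\asymp$ may depend on the family. They do not depend on $R$ or $\tau$.

### 4.1. A collar

Choose Hermitian norms on the $\mathcal O(D_j)$, with canonical sections $s_j$, and put $\ell_j=-\frac1{2\pi}\log\|s_j\|$. Then $\operatorname{Im}\tau=\sum\ell_ja_j+O(1)$. Hence $|\ell_j|\le CR$ over $\mathbb B_R$.

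Choose a compact connected smooth domain $Y'\subset Y$ such that $\pi_1Y'\to\pi_1Y$ is surjective. Let $\widehat Y'$ be its preimage in $\widehat Y$. Choose a linear right inverse $b$ of $a_I$ with $b(w)\in\mathbb R^I_{>0}$.

Using $b$, adjust the norms so that $\operatorname{Im}\tau=a_I(\ell)$ exactly near $Y'$, where $\ell=(\ell_j)_{j\in I}$. Take a collar $[0,\varepsilon_0)^I\times\widehat Y'$ in $\widehat{\mathcal X}$ whose first coordinates are the $\|s_j\|$. Using $b$ and the $T^I$-action, correct it so that $\theta$ depends only on the second factor. We write its points as $(\ell,q)$.

Put $Q=\widehat Y'\cap\theta^{-1}(0)$. This compact manifold with boundary is a bundle over $Y'$, whose fibres are finite unions of $d$-dimensional tori. The homotopy sequence of $\theta$ gives $\pi_0Q=\Gamma/\Gamma_1$.

Let $P\subset\ker a_I\cong\mathbb R^d$ be a small cube centred at $0$. Define embeddings
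$$\iota_\tau:2P\times Q\to X_\tau,\qquad(p,q)\mapsto\big(b(\operatorname{Im}\tau)+Rp,\ \ b(\operatorname{Re}\tau)\cdot q\big).$$
Call the image $W_\tau$. Taking $P$ and $\varepsilon$ small, we have $\ell_j\ge2\varepsilon R$ on $W_\tau$ for all $j\in I$.

Let $V(\tau)=\int_{X_\tau}|\eta|^2$, and let $\mu_\tau=|\eta|^2/V(\tau)$.

**Lemma 4.1.** *We have $V(\tau)\asymp R^de^{-4\pi\kappa(\operatorname{Im}\tau)}$ and $\iota_\tau^*\mu_\tau\asymp dp\,dq$.*

*Proof.* In the collar, $|\tilde\eta|^2$ is comparable to $e^{-4\pi\lambda(\ell)}d\ell$ times a fixed volume form on $\widehat Y'$. Since $I$ is essential,
$$\iota_\tau^*|\eta|^2\asymp R^de^{-4\pi\kappa(\operatorname{Im}\tau)}\,dp\,dq .$$
It remains to prove the upper bound for $V$.

Cover $f^{-1}(0)$ by finitely many small charts, each centred on some $D_J^\circ$. If $P_J(w)$ is empty, the chart misses $X_\tau$ for small $\varepsilon$ and large $R$.

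Otherwise $a_J$ is surjective, and we can choose coordinates with $t=\prod z_j^{a_j}$. The chart then contributes at most
$$C\int_{P_J(\operatorname{Im}\tau)}e^{-4\pi\lambda(u)}\,du .$$
Let $J_0$ be the support of a vertex of $P_J(w)$ minimizing $\lambda$. Then
$$\lambda(u)=\kappa'(a_Ju)+\sum_{j\in J\setminus J_0}\lambda_j'u_j,\qquad\lambda_j'\ge0,$$
for a rational form $\kappa'$. The $u_j$ with $j\notin J_0$ are coordinates on the domain of integration, and they lie in $[0,CR]$.

If $\kappa'\ne\kappa$, then $\kappa'>\kappa$ near $w$, and the contribution is exponentially smaller than required. If $\kappa'=\kappa$, then $J_0\cup\{j:\lambda'_j=0\}$ is essential. So at most $d$ of the $\lambda_j'$ vanish, which gives the bound. ∎

### 4.2. Comparison with a model metric

Let $\omega_0$ be a Kähler form on $\overline{\mathcal X}$, and put
$$\omega'=\omega_0+R^{-1}\,\mathrm i\partial\bar\partial\sum_j\ell_j^2 .$$
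The forms $\mathrm i\partial\bar\partial\ell_j$ extend smoothly across $D$, and $|\ell_j|\le CR$. After multiplying $\omega_0$ by a large fixed constant, we have over $\mathbb B_R$
$$\omega'\asymp\omega_0+R^{-1}\sum_j\mathrm i\,\partial\ell_j\wedge\bar\partial\ell_j .$$
Let $g'$ be the associated metric. Then
$$|d\ell_j|_{g'}\le C\sqrt R.\tag{4.1}$$

Consider the part of the collar where $\ell_j\ge\varepsilon R$ for all $j\in I$. In local holomorphic coordinates $(z_I,y)$, the $z_j$ are exponentially small there. Hence $g'\asymp|dy|^2+R^{-1}\sum|d\log z_j|^2$. In terms of fixed metrics on $Y'$, $\widehat Y'$ and $Q$, this says
$$g'\asymp g_Y+R^{-1}\big(|d\ell|^2+g_{\widehat Y}\big),\qquad\iota_\tau^*g'\asymp R\,|dp|^2+g_Y+R^{-1}g_Q.\tag{4.2}$$
In particular, the $g'$-volume on $W_\tau$ is comparable to $\mu_\tau$.

By Yau's theorem, $X_\tau$ has a unique Ricci-flat Kähler form $\omega$ in the class of $\omega_0$. Call its metric $g$. Its normalized volume is $\mu_\tau$. Distances and balls in $X_\tau$ refer to $g$, and $\langle\cdot\rangle$ denotes integration against $\mu_\tau$.

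**Lemma 4.2.** *We have*
$$\langle\operatorname{tr}_\omega\omega'\rangle=n,\qquad\int_{W_\tau}\operatorname{tr}_{\omega'}\omega\ d\mu_\tau\le C,\qquad\operatorname{diam}X_\tau\le C\sqrt R .$$

*Proof.* The forms $\omega$ and $\omega'$ are cohomologous on $X_\tau$. So $\int\omega'\wedge\omega^{n-1}$ and $\int\omega\wedge\omega'^{\,n-1}$ both equal the constant $\int\omega_0^n$. This gives the first two claims.

Let $Q^c$ be a component of $Q$. By the second claim and (4.2), the map
$$\iota_\tau:(2P\times Q^c,\ R|dp|^2+g_Q)\to(X_\tau,g)\tag{4.3}$$
has bounded mean energy. By Lemma 2.3, some ball $B(x,r)$ with $r\le C\sqrt R$ has measure at least $C^{-1}$.

If $|xy|=L>r$, Bishop–Gromov at $y$ gives
$$C^{-1}\le\mu_\tau\big(B(y,L+r)\setminus B(y,L-r)\big)\le1-\Big(\frac{L-r}{L+r}\Big)^{N}\le\frac{2Nr}L .$$
Hence $L\le C\sqrt R$. ∎

We use the standard lower bound for the Green function under $\operatorname{Ric}\ge0$ [BM, Theorem 3.2]. It says that $\Delta u\le a$, for a constant $a\ge0$, implies $\min u\ge\langle u\rangle-C\operatorname{diam}^2a$. On $X_\tau$ we therefore have
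$$\Delta u\le a\quad\Longrightarrow\quad\min u\ge\langle u\rangle-CRa.\tag{4.4}$$
Here $\Delta=\operatorname{tr}_\omega\mathrm i\partial\bar\partial$.

## 5. The monodromy

### 5.1. Horizontal lifts

On each fibre write $\omega=\omega'+\mathrm i\partial\bar\partial\varphi$ with $\langle\varphi\rangle=0$. The function $\varphi$ is smooth in $\tau$. Since $\Delta\varphi\le n$, (4.4) gives $\varphi\ge-CR$, and hence
$$\langle|\varphi|\rangle\le CR.\tag{5.1}$$

On the total space put $\Omega=\omega'+\mathrm i\partial\bar\partial\varphi$. Let $v_i$ be the $(1,0)$ lift of $\partial_i=\partial/\partial\tau_i$ that is $\Omega$-orthogonal to the fibres. Regarding $(1,1)$-forms as Hermitian forms, put
$$c=\sum_i\Omega(v_i,v_i),\qquad H(\tau)=\sum_i\langle\omega'(v_i,v_i)\rangle,\qquad E(\tau)=-\sum_i\partial_i\bar\partial_i\log V .$$
Thus $H$ measures the speed of the horizontal flows in the model metric, and $E$ is the trace of the Weil–Petersson form.

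Schumacher's identity [Sch], in its Ricci-flat form (see [BCS]), states that on each fibre
$$\Delta c+\sum_i|\bar\partial v_i|^2=E(\tau).\tag{5.2}$$
To check it, take one base variable and a local potential $\Phi$ of $\Omega$. Choose coordinates with $\Phi_{a\bar b}=\delta_{ab}$ and $\Phi_{\tau\bar b}=0$ at a given point. There, both $\Delta c+|\bar\partial v|^2$ and $\partial_\tau\bar\partial_\tau\log\det(\Phi_{a\bar b})$ equal
$$\sum_a\Phi_{a\bar a\tau\bar\tau}-\sum_{a,b}|\Phi_{a\bar b\tau}|^2 .$$
The determinant is the squared modulus of a holomorphic unit divided by $V(\tau)$, which gives (5.2).

Integrating (5.2) shows that $E=\sum_i\langle|\bar\partial v_i|^2\rangle\ge0$.

**Lemma 5.1.** *The mean of $R^2E+RH$ over the concentric ball $\frac12\mathbb B_R$ is bounded.*

*Proof.* Let $\chi_R\ge0$ be a rescaling of a fixed smooth bump function. Take it supported in $\mathbb B_R$, constant on $\frac12\mathbb B_R$, and of integral 1. For any smooth function $u$, integration by parts gives
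$$\Big|\int\chi_R\sum_i\partial_i\bar\partial_iu\Big|\le CR^{-2}\sup|u|.\tag{5.3}$$
By Lemma 4.1, $\log V$ is affine up to a bounded error. So $\int\chi_RE\le CR^{-2}$.

To bound $H$, we first compare it with $c$. By (5.2) and (4.4),
$$\langle c\rangle\le\min_{X_\tau}c+CRE .$$
Restrict the family to a line parallel to a coordinate axis. By the normalization of $\varphi$,
$$f_*\Omega^{n+1}-f_*(\omega'\wedge\Omega^n)=\mathrm i\partial\bar\partial f_*(\varphi\,\Omega^n)=0 .$$
Expand both terms using the horizontal splitting, and sum over the coordinate directions. This gives
$$(n+1)\langle c\rangle=H+\langle c\operatorname{tr}_\omega\omega'\rangle\ \ge\ H+n\min_{X_\tau}c .$$
Therefore
$$H\le\min_{X_\tau}c+CRE.\tag{5.4}$$

Next we bound $\min c$ using holomorphic sections. Take a chart $(z_I,y)$ at a point of $Y$ in which $t=\prod z_j^{a_j}$. Over $\mathbb B_R$, consider the sections
$$\sigma(\tau)=\big(\exp(2\pi\mathrm i(b\tau+\zeta)-2\pi Rp),\ y\big).$$
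The parameters are $p\in P$, $\zeta\in\ker(T^I\to\mathbb R^m/\Gamma)$, and $y$ in a small ball.

Along these sections, $\sigma^*\omega_0$ is exponentially small and $d(\ell_j\circ\sigma)$ is bounded. So $\sigma^*\omega'$ has trace at most $C/R$. Since $\Omega$ is positive on the fibres, $v_i$ minimizes $\Omega(v,v)$ among all lifts $v$ of $\partial_i$. Hence
$$\min_{X_\tau}c\le\operatorname{tr}\sigma^*\Omega\le\frac CR+\sum_i\partial_i\bar\partial_i(\varphi\circ\sigma).$$

Average this inequality uniformly over $(p,\zeta,y)$. By Lemma 4.1 and the local form of $\tilde\eta$, the distribution of $\sigma(\tau)$ is at most $C\mu_\tau$. By (5.1), the average of $\varphi\circ\sigma$ is therefore $O(R)$ throughout $\mathbb B_R$.

Now (5.3) gives $\int\chi_R\min_{X_\tau} c\le C/R$. By (5.4), $\int\chi_RH\le C/R$. ∎

By Fubini we can choose $\tau_R\in\frac14\mathbb B_R$ such that the integral of $R^2E+RH$ over each segment $\tau_R+[0,1]e_i$ is bounded. These segments are loops in $\mathcal B$. Put $M_R=X_{\tau_R}$, and drop the subscript $\tau_R$ from $\mu$ and $\iota$.

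Flowing along $v_i+\bar v_i$ for unit time gives a diffeomorphism of $M_R$. Since $\Omega$ is closed, the flows preserve the fibrewise symplectic forms, and hence the measures $\mu_\tau$. We obtain a measure-preserving action $\xi\mapsto\phi_\xi$ of the free group $\mathsf F$ on $m$ letters. Write $[\xi]$ for the image of $\xi$ in $\Gamma$.

For each word $\xi$, the following hold.

**(M1)** The flow joins $x$ to $\phi_\xi x$ by a path in $\mathcal X$ whose image under $\theta$ is a loop of class $[\xi]$. The mean $g'$-length of this path is at most $C_\xi R^{-1/2}$.

**(M2)** The metrics $g$ and $\phi_\xi^*g$ are joined by a path of Ricci-flat metrics with normalized volume $\mu$, satisfying $\iint|\dot g_s|\,d\mu\,ds\le C_\xi/R$.

Both follow from Cauchy–Schwarz. For (M1), use the bound on $H$. For (M2), the pulled-back symplectic form is constant and the variation of the complex structure is $\bar\partial v_i$. So $|\dot g|\le C|\bar\partial v_i|$, and we use the bound on $E$.

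### 5.2. How far the monodromy moves points

Fix concentric closed coordinate balls $U'\Subset U$ in the interior of $Y'$. Over $U$, the map $\theta$ lifts to $\mathbb R^m/\Gamma_0$. The level sets of this lift decompose $Q|_U$ into sheets
$$Q_\gamma\cong(\mathbb R/\mathbb Z)^d\times U,\qquad\gamma\in\Gamma/\Gamma_0 .$$
The sheets with $\gamma\in\Gamma_1/\Gamma_0$ all lie in one component of $Q$.

Put $W^0=\iota(P\times Q_0|_{U'})$. Its measure is bounded below. Its points have coordinates $p\in P$ and $y\in U'$, together with a torus coordinate.

**Lemma 5.2.** *There are sets $S_R\subset W^0$ with $\mu(S_R)\ge C^{-1}$ and the following properties.*

**(S1)** *For $x,x'\in S_R$,*
$$C^{-1}\sqrt R\,|p-p'|\le|xx'|\le C\big(\sqrt R\,|p-p'|+|y-y'|+R^{-1/2}\big).$$

**(S2)** *For each word $\xi$, all $R\ge R_\xi$ and all $x\in S_R$, with constants depending on $\xi$,*
$$|x\,\phi_\xi x|\ \begin{cases}\le CR^{-1/2}&\text{if }[\xi]\in\Gamma_0,\\ \asymp1&\text{if }[\xi]\in\Gamma_1\setminus\Gamma_0,\\ \asymp\sqrt R&\text{if }[\xi]\notin\Gamma_1.\end{cases}$$

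*Proof.* There are countably many inequalities. So it suffices to prove each one outside a set of arbitrarily small measure $\epsilon$, with constants depending on $\epsilon$. Since $\phi_\xi$ preserves $\mu$, we may require both $x$ and $\phi_\xi x$ to avoid any such exceptional set.

*Position of $\phi_\xi x$.* By (M1), outside a set of small measure the path from $x$ to $\phi_\xi x$ has $g'$-length at most $CR^{-1/2}$. By (4.2), for $x\in W^0$ and large $R$ this path stays in the collar over $U$. Its endpoint lies in $\iota(2P\times Q_{[\xi]})$, and its coordinates satisfy
$$\sqrt R\,|p-p'|+|y-y'|\le CR^{-1/2}.\tag{5.5}$$

*Upper bounds.* Give $2P\times Q_0$ the product metric $R|dp|^2+R^{-1}|d\vartheta|^2+|dy|^2$, where $\vartheta$ is the torus coordinate. By (4.2) and Lemma 4.2, $\iota$ has bounded mean energy for this metric. Lemma 2.3 gives the upper bound in (S1). Together with (5.5), it also gives the first case of (S2).

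If $[\xi]\in\Gamma_1$, then $x$ and $\phi_\xi x$ lie in the image of one component $2P\times Q^c$. Lemma 2.3 applied to (4.3), together with (5.5), gives $|x\,\phi_\xi x|\le C$. The last upper bound is the diameter bound.

*Lower bounds.* Let $\psi$ be a function on $M_R$ with $|d\psi|_{g'}\le L$. By Lemma 4.2, $\langle|d\psi|_g^2\rangle\le CL^2$. By Lemma 2.3, $\psi$ is then $CL$-Lipschitz for $g$ outside a set of small measure. We apply this three times.

First take $\psi=\ell_j/\sqrt R$ for $j\in I$. By (4.1), this gives the lower bound in (S1).

Next take a fixed cutoff function of $(p,y)$ on $\iota(2P\times Q_0)$, equal to 1 on $W^0$ and extended by zero. Here $L\le C$. If $[\xi]\notin\Gamma_0$, it takes the value 1 at $x$ and 0 at $\phi_\xi x$. Hence $|x\,\phi_\xi x|\ge C^{-1}$.

For the last bound, note that the preimage of $\overline Y$ in $\widehat{\mathcal X}$ is a compact manifold with corners, with interior $\widehat Y$. So $\theta$ lifts to $\mathbb R^m/\Gamma_1$ over a neighbourhood $\mathcal U$ of $\overline Y$. We may assume that $\overline{\mathcal U}$ meets no other component of $D_I$. The lift is locally constant on $M_R\cap\mathcal U$.

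Choose a smooth function $\chi$ equal to 0 on $(-\infty,\varepsilon]$ and to 1 on $[2\varepsilon,\infty)$. Put $\psi=\prod_{j\in I}\chi(\ell_j/R)$ on the part of $M_R\cap\mathcal U$ where the lift has the same value as on $W^0$. Put $\psi=0$ elsewhere.

For large $R$ the product vanishes near $\partial\mathcal U$, so $\psi$ is smooth. By (4.1), $L\le CR^{-1/2}$. If $[\xi]\notin\Gamma_1$, then $\psi(x)=1$ and $\psi(\phi_\xi x)=0$. Hence $|x\,\phi_\xi x|\ge C^{-1}\sqrt R$. ∎

## 6. Proof of Theorem 3.1

### Step 1: base points

There are subsets $S'_R\subset S_R$, of measure bounded below, whose points $x$ satisfy the following.

**(B1)** For all $r>0$, we have $\mu(S_R\cap B(x,r))\ge C^{-1}\mu(B(x,r))$.

**(B2)** For each word $\xi$, each integer $L\ge1$ and each $s\in\{1,\sqrt R\}$, the mean of
$$\min\Big(1,\ s^{-1}\big|\,|\phi_\xi z\ \phi_\xi z'|-|zz'|\,\big|\Big)$$
over $(z,z')\in B(x,Ls)^2$ is at most $C_{\xi,L}/R$.

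For (B1), consider the points of $S_R$ that are centres of some ball in which $S_R$ has density less than $\epsilon$. By the Vitali covering lemma and Bishop–Gromov, they form a set of measure at most $5^N\epsilon$.

For (B2), integrate the mean over $x\in M_R$. By doubling, the result is at most $C_L$ times the left side of Lemma 2.4 with $r=2Ls$. By (M2) it is $O(1/R)$. Now apply Markov's inequality, with summable losses over the countably many conditions.

Along a sequence $R\to\infty$, the spaces $R^{-1/2}M_R$ converge to a compact space $Z_1$. By Lemma 2.1 we can choose $x_R\in S_R'$ such that
$$(M_R,x_R)\to(Z_0,z_0),\qquad Z_0=\mathbb R^l\times Z',\qquad l\ge\dim Z_1,$$
where $Z'$ contains no line.

Let $(Z,s)$ denote either $(Z_1,\sqrt R)$ or $(Z_0,1)$. Let $\mathfrak m_R\to\mathfrak m$ be the normalized measures on $(s^{-1}M_R,x_R)$. Let $\nu\le\mathfrak m$ be a limit of $\mathfrak m_R|_{S_R}$. By (B1), for balls about the base point,
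$$\nu(\overline B_L)\ge C^{-1}\mathfrak m(B_L)\qquad\text{for all }L>0.\tag{6.1}$$

### Step 2: dimensions

By (S1), the support of $\nu$ in $Z_1$ is covered by $C\epsilon^{-d}$ balls of radius $\epsilon$, for every small $\epsilon$. This support has positive measure. So $\dim Z_1\le d$ by (R2).

On $S_R\cap B(x_R,2)$, the lower bound in (S1) shows that $(\sqrt R\,p,y)$ ranges over a set of bounded diameter in $\mathbb R^d\times\mathbb R^{2n-2d}$. By the upper bound in (S1), $\operatorname{supp}\nu\cap\overline B_1\subset Z_0$ is covered by $C\epsilon^{-(2n-d)}$ balls of radius $\epsilon$. Hence $\dim Z_0\le2n-d$.

### Step 3: the limit actions

For $Z=Z_1$, consider all words $\xi$. For $Z=Z_0$, consider those with $[\xi]\in\Gamma_1$.

By (S2), $\phi_\xi$ moves the points of $S_R\cap B(x_R,s)$ by $O(s)$. By (B1), this set has $\mathfrak m_R$-measure bounded below. So by (B2), $\phi_\xi$ maps all but $o(1)$ of the measure of $B(x_R,Ls)$ into $B(x_R,C_{\xi,L}\,s)$.

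It follows that $(\mathrm{id},\phi_\xi)_*\mathfrak m_R$ subconverges to a measure on $Z\times Z$ with first marginal $\mathfrak m$ and second marginal at most $\mathfrak m$. By (B2), any two points $(x,x')$ and $(z,z')$ of its support satisfy $|xz|=|x'z'|$.

The support is therefore the graph of a distance-preserving map $\bar\phi_\xi:Z\to Z$, and $\phi_\xi\to\bar\phi_\xi$ locally in measure. A diagonal subsequence works for all words at once.

Since the $\phi_\xi$ preserve measure, this convergence is compatible with composition. So $\xi\mapsto\bar\phi_\xi$ is a group action by isometries. It preserves $\mathfrak m$, by the marginal inequality applied to both $\xi$ and $\xi^{-1}$.

The bounds (S2) pass to the limit on $\operatorname{supp}\nu$, which has positive measure. By (R4), $\bar\phi_\xi$ is the identity on $Z_1$ exactly when $[\xi]\in\Gamma_1$. It is the identity on $Z_0$ exactly when $[\xi]\in\Gamma_0$.

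Thus $\Gamma/\Gamma_1$ acts faithfully on $Z_1$, and $\Gamma_1/\Gamma_0$ acts faithfully on $Z_0$.

### Step 4: the action on $\mathbb R^l$ is trivial

Since $Z'$ has no lines, every isometry of $Z_0$ is a product of isometries of $\mathbb R^l$ and $Z'$. Suppose some $\bar\phi_\xi$ acts nontrivially on $\mathbb R^l$. It has finite order, so its linear part is nontrivial.

The points that it moves by at most $C_\xi$ then lie in $\Sigma\times Z'$, where $\Sigma\subset\mathbb R^l$ is a slab between two parallel hyperplanes. By (S2), this set contains $\operatorname{supp}\nu$. By doubling on $Z'$, its relative measure in $\overline B_L$ is $O(1/L)$. This contradicts (6.1).

So $\Gamma_1/\Gamma_0$ acts faithfully on $Z'$, preserving its measure. This proves Theorem 3.1, and with it Theorems A and B. ∎

## 7. Genus one curves and K3 surfaces

### Proof of Theorem C

The group $A=\Gamma/\operatorname{rad}\beta$ carries a perfect alternating pairing. So $A\cong A'\times A'$, where $A'$ has order $\operatorname{ind}(\alpha)$ and exponent $\operatorname{per}(\alpha)$.

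If these are equal, then $A'$ is cyclic and $\alpha$ is a symbol. It is then split by a genus one curve, by [AA, Theorem C]. Classes of index 4 are split by [dJH].

Conversely, suppose a genus one curve splits $\alpha$. It suffices to show that $A'$ is cyclic or that $|A'|\le4$. Apply Theorem 3.1 with $n=1$, so that the fibres are flat tori.

*Case $d=1$.* Here $Y$ is a point, so $\Gamma_0=\Gamma_1$. The space $Z_1$ is a compact limit of flat tori whose areas tend to zero, so it is a circle or a point. Hence $\Gamma/\Gamma_1$ is cyclic or has order 4.

By the first inequality in (3.2), $\operatorname{ind}(\alpha)\le|A/A_1|$. This is at most $\operatorname{per}(\alpha)$ in the cyclic case, and at most 4 otherwise.

*Case $d=0$.* Here $Z_1$ is a point, so $\Gamma_1=\Gamma$ and $\Gamma_0\subset\operatorname{rad}\beta$. Thus $A$ is a quotient of $G=\Gamma/\Gamma_0$.

The group $G$ acts faithfully on $Z_0$. As a pointed limit of flat tori of fixed area, $Z_0$ is a flat torus or a line. The translations in $G$ form a subgroup generated by two elements. The group of linear parts is cyclic or is a Klein four-group containing $-1$.

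In the first case $G$ is generated by three elements, so $A'$ is cyclic. In the second case the translations in $G$ are 2-torsion, because $G$ is abelian. Then $|G|\le16$ and $|A'|\le4$. ∎

### The two K3 questions

Ho and Lieblich also asked whether every class is split by a K3 surface, and whether every class is split by a curve on a K3 surface. Both questions have elementary answers. They may be known to experts, and we record them for completeness.

*No K3 surface splits a class of prime period $p\ge5$.* If $X$ splits $\alpha$, it carries an $\alpha$-twisted line bundle $L$. The cohomology groups of $L^j$ are $j\alpha$-twisted vector spaces, so $p\mid\chi(L^j)$ for $j=1,2,3$. But $\chi(L^j)$ is quadratic in $j$, so
$$2=\chi(\mathcal O_X)=3\chi(L)-3\chi(L^2)+\chi(L^3).$$
This is a contradiction. The argument gives nothing when $\chi(\mathcal O_X)=0$, as happens for every odd-dimensional variety with trivial canonical bundle.

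*Over an infinite field, every K3 surface $S$ contains a smooth curve splitting any given class.* Represent the class by a central simple algebra $\mathcal A$. Take a general element $u\in\mathcal A\otimes H^0(S,\mathcal O(1))$, with $\mathcal O(1)$ very ample. Geometrically, $u$ is a general square matrix of linear forms. So $\{\operatorname{Nrd}u=0\}$ is a smooth geometrically connected curve, along which $u$ has corank one. The right annihilator of $u$ maps this curve to the Severi–Brauer variety of $\mathcal A$.

## References

- [AA] B. Antieau, A. Auel, *Explicit descent on elliptic curves and splitting Brauer classes*, arXiv:2106.04291.
- [AAS] B. Antieau, A. Auel, F. Scavia, *Splitting Brauer classes by genus one curves over number fields*, arXiv:2607.26915.
- [Ba] Ş. Basarab, *Relative elimination of quantifiers for Henselian valued fields*, Ann. Pure Appl. Logic 53 (1991).
- [BCS] M. Braun, Y.-J. Choi, G. Schumacher, *Kähler forms for families of Calabi–Yau manifolds*, arXiv:1702.07886.
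- [BJ] S. Boucksom, M. Jonsson, *Tropical and non-Archimedean limits of degenerating families of volume forms*, arXiv:1605.05277.
- [BM] S. Bando, T. Mabuchi, *Uniqueness of Einstein Kähler metrics modulo connected group actions*, Adv. Stud. Pure Math. 10 (1987).
- [Br] E. Brussel, *The division algebras and Brauer group of a strictly Henselian field*, J. Algebra 239 (2001).
- [CC] J. Cheeger, T. Colding, *Lower bounds on Ricci curvature and the almost rigidity of warped products*, Ann. of Math. 144 (1996).
- [dJH] A. J. de Jong, W. Ho, *Genus one curves and Brauer–Severi varieties*, Math. Res. Lett. 19 (2012).
- [HK] P. Hajłasz, P. Koskela, *Sobolev met Poincaré*, Mem. Amer. Math. Soc. 145 (2000).
- [HL] W. Ho, M. Lieblich, *Splitting Brauer classes using the universal Albanese*, arXiv:1805.12566.
- [KM] M. Kell, A. Mondino, *On the volume measure of non-smooth spaces with Ricci curvature bounded below*, Ann. Sc. Norm. Super. Pisa 18 (2018).
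- [KW] V. Kapovitch, B. Wilking, *Structure of fundamental groups of manifolds with Ricci curvature bounded below*, arXiv:1105.5955.
- [LT] Y. Li, V. Tosatti, *Diameter bounds for degenerating Calabi–Yau metrics*, arXiv:2006.13068.
- [ORS] D. Ofek, Z. Reichstein, F. Scavia, *Finite abelian subgroups of algebraic groups*, arXiv:2608.01595.
- [RS] Z. Reichstein, F. Scavia, *Brauer classes not split by genus one curves*, Invent. Math. (2026), arXiv:2508.07447.
- [Sch] G. Schumacher, *Curvature of higher direct images and applications*, arXiv:1002.4858.
- [SZ] J. Santos-Rodríguez, S. Zamora-Barrera, *On fundamental groups of RCD spaces*, arXiv:2210.07275.
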